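\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Main Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\Af}{\mathbb A_f}
\newcommand{\cX}{\mathcal X}\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}
\newcommand{\han}{h^{\mathrm{an}}}\newcommand{\EE}{\mathbb E}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\GSpin}{GSpin}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\Fil}{Fil}
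\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\length}{length}

\title{Arithmetic volumes and mixed volumes of orthogonal Shimura varieties for arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every even lattice of signature $(m-2,2)$ defines an integral structure on the line bundle of modular forms of the associated Shimura variety. We compute all top arithmetic intersection numbers of these bundles, for arbitrary and possibly different lattices in the same space, with no prime excluded. For a single lattice the result is H\"ormann's volume formula minus explicit local terms, which are positive precisely at the primes where the lattice is not maximal. The case of two lattices gives the heights of all Hecke correspondences. Heights of special cycles follow as well.
\end{abstract}

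\tableofcontents

\section{Introduction}

Let $(V,Q)$ be a rational quadratic space of signature $(m-2,2)$, $m\ge2$, and put $\ip{x,y}=Q(x+y)-Q(x)-Q(y)$. Let $\mathbb D$ be the space of isotropic lines $\C z\subset V_\C$ with $\ip{z,\bar z}<0$. For $G=\GSpin(V)$ and a sufficiently small compact open subgroup $K$ we have the Shimura variety
\[ X=G(\Q)\backslash \mathbb D\times G(\Af)/K \]
of dimension $d=m-2$. We regard its canonical model as a scheme over $\Q$. The tautological line bundle $\omega$ carries the Petersson metric $\|z\|^2=-\ip{z,\bar z}/(4\pi e^\gamma)$, where $\gamma$ is Euler's constant. We write $\Omega$ for its Chern form and $\vol(X)=\int_X\Omega^d$.

Lattices and overlattices are always understood to be even, that is, $Q$ takes integral values on them. A lattice $L\subset V$ determines an integral structure $\omega_L$ on $\omega$. At a prime $p$ one embeds $L$ primitively into a lattice which is self-dual at $p$, and pulls back from the smooth integral model of the larger Shimura variety (section \ref{smodels}). For lattices $L_0,\dots,L_d$ in $V$ we put
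\[ h(L_0,\dots,L_d)=\frac{\widehat{\deg}(\overline\omega_{L_0}\cdots\overline\omega_{L_d})}{\vol(X)},\qquad h(L)=h(L,\dots,L). \]
These numbers do not change under finite coverings. Since $\vol(X)$ is classical, to know $h(L)$ is to know the arithmetic volume.

Kudla's conjectures \cite{KuMSRI} predict that such numbers are derivatives of Euler products. H\"ormann \cite{H} proved a formula of this kind for $h(L)$, modulo rational multiples of $\log2$ and of $\log p$ for the primes whose square divides the discriminant $D$ of $L$. He also computed heights of special cycles, essentially those of dimension at least $2$. There he excludes all $p\mid 2D$, and further primes depending on the cycle. The compactifications which he had to assume were constructed by Madapusi Pera \cite{MP}.

More precise results are known for $m\le5$: for CM points \cite{CS,NT}, modular curves \cite{Kuehn} and their Hecke correspondences \cite{Aut,BKK1}, Shimura curves \cite{KRY}, Hilbert modular surfaces \cite{BBK}, and the Siegel threefold \cite{JvP}. Chen and Zhu \cite{CZ} have proved the whole arithmetic Siegel--Weil formula on the product of two modular curves. In arbitrary dimension, \cite{LZ,XL} treat its non-singular coefficients at good primes, and \cite{BH,Guo} compute volumes of unitary Shimura varieties.

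Our result needs some notation. For a $\Z_p$-lattice $L$ of rank $m$ let $D(L)=[L^*:L]$ and $\bar L=L/pL$. Let $\rad\bar L$ be the space of $x\in\bar L$ with $Q(x)=0$ and $\ip{x,\bar L}=0$. Put $t(L)=\dim\rad\bar L$ and $u=u(L)=m-t(L)$. Let $\varepsilon=\varepsilon(L)$ be $0$ if $u$ is odd. If $u$ is even, let $\varepsilon=1$ if $\bar L/\rad\bar L$ is split or zero, and $\varepsilon=-1$ otherwise. Define
\[ \zeta_p(L;s)=\frac{1+\varepsilon p^{-u/2-s}}{\prod_{1\le i\le u/2}(1-p^{-2i-2s})},\qquad \xi_p(L;s)=D(L)^{(m-1+s)/2}\zeta_p(L;s). \]
If the argument $s$ is omitted, we mean the value at $s=0$. For a finite abelian $p$-group $A$ of rank $k\ge1$ let $\chi(A)=\prod_{i=1}^{k-1}(1-p^i)$, and let $\chi(0)=0$. Put
\[ \delta_p(L)=\sum_{L'\supseteq L}\chi(L'/L)\frac{\xi_p(L')}{\xi_p(L)}\in\Q, \]
where $L'$ runs through the finitely many overlattices of $L$. For a $\Z$-lattice these symbols refer to $L_p=L\otimes\Z_p$, and we set
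\[ \xi(L;s)=2^{(m-2)s/2}\prod_{k=2}^m\frac{\Gamma(\frac{k+s}2)}{2\pi^{(k+s)/2}}\ \prod_p\xi_p(L;s), \]
using analytic continuation if $m=2$. Finally, $\mob$ is the M\"obius function of finite abelian groups. It is multiplicative over primes, equal to $(-1)^kp^{k(k-1)/2}$ on $(\Z/p)^k$, and zero on all other $p$-groups.

\begin{thm}\label{main}
Let $V$ be any rational quadratic space of signature $(m-2,2)$, and $L\subset V$ any lattice. The following statements hold in $\R$.
\begin{enumerate}
\item $\displaystyle h(L)=\frac{\xi'(L;0)}{\xi(L;0)}-\sum_p\delta_p(L)\log p$.
\item $\delta_p(L)\ge0$, with equality if and only if $L_p$ is maximal.
\item Let $L_0,\dots,L_d$ be lattices containing $L$. For an overlattice $L''$ of $L$, let $P(L'')$ be the proportion, among the generating tuples $(\nu_0,\dots,\nu_d)$ of $L''/L$, of those with $\nu_i\in L_i/L$ for all $i$. Put $P(L'')=0$ if there is no generating tuple. Then
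\[ h(L_0,\dots,L_d)=\sum_{L\subseteq L'\subseteq L''}P(L'')\,\mob(L''/L')\,h(L'). \]
\item Let $Z=Z(L,M,\kappa)$ be a non-empty special cycle of any codimension $n\le m-2$, with $M$ positive definite. Then
\[ \frac{\hgt(Z)}{\vol(Z)}=\frac{d}{ds}\log\bigl(\xi(L;s)\mu(L,M,\kappa;s)\bigr)\Big|_{s=0}-\sum_p\delta_p(L,M,\kappa)\log p. \]
If $L$ is maximal and $m\ge2n+3$, all $\delta_p(L,M,\kappa)$ vanish.
\end{enumerate}
\end{thm}

Here $\hgt(Z)$ is the height of the Zariski closure, $\mu$ is a product of representation densities (\ref{defmu}, \ref{global}), and $\delta_p(L,M,\kappa)$ is the rational number (\ref{defdelta}). For odd $p$, the functions $\xi_p$ and $\mu_p$ are the Euler factors of $\widetilde\lambda^{-1}$ and $\widetilde\mu$ in \cite{H}. The corrections vanish at the primes admitted there. By 1.\ and 2., H\"ormann's volume formula is correct at an odd prime exactly when $L$ is maximal at that prime.

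In 3.\ we may take $L=\bigcap L_i$, so 1.\ and 3.\ determine all mixed volumes. The two projections of the Hecke correspondence of $g\in G(\Af)$ pull $\omega_L$ back to $\omega_L$ and $\omega_{gL}$. We therefore obtain the heights of all Hecke correspondences. The simplest case is the following.

\begin{cor}\label{hecke}
Let $L_p$ be self-dual, and let $L^\dagger$ be a Kneser $p$-neighbour of $L$. For $a+b=m-1$ we have
\[ h(\underbrace{L,\dots,L}_a,\underbrace{L^\dagger,\dots,L^\dagger}_b)=h(L)+\frac{(p^a-1)(p^b-1)}{\#\{0\ne x\in L/pL:Q(x)=0\}}\,\log p. \]
\end{cor}

As in \cite{BBK,H}, the proof of 1.\ is an induction. It uses Borcherds products, Kudla's formula for their integrals, and the vanishing of lacunary modular forms. To reach non-maximal lattices we also induct on $t(L_p)$, and we restrict the Borcherds products of Howard and Madapusi Pera \cite{HMP} from a larger variety. Varying that variety is a form of the embedding trick of \cite{Bo1,HM}. The terms $\delta_p$ are what is needed to differentiate H\"ormann's orbit equation at every prime. Part 3.\ rests on a formula for $\omega_{L'}\otimes\omega_L^{-1}$ as a sum of vertical special divisors. We combine it with a numerical form of the linear invariance of special cycles, an idea taken from \cite{HM}. We do not treat Green currents or vertical components of the cycles $Z$, which enter the full form of Kudla's conjectures.

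In section \ref{sdens} we prove the identities between densities. Sections \ref{smodels} and \ref{sheights} deal with integral models and heights. In section \ref{schange} we compare different lattices. Section \ref{sborch} contains the inductive step, and section \ref{sproof} the proof of the Main Theorem. Two appendices contain lemmas on quadratic forms and the positivity of $\delta_p$.

Throughout, $H$ is the hyperbolic plane. We call $V$ \emph{exceptional} if $m=3$ and $V$ is isotropic, or if $m=4$ and $V$ is split.

\section{Representation densities and overlattices}\label{sdens}

\begin{para}\label{defmu}
Until \ref{global} all lattices are over $\Z_p$. Let $M$ be a free module of rank $n\le m-2$ with a non-degenerate $\Q_p$-valued quadratic form $Q_M$, and let $\kappa\in\Hom(M,L^*/L)$. For an integer $s\ge0$ we view $\kappa$ as a coset in $\Hom(M,L^*\perp H^s)$, and give it volume $1$. The density
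\[ \beta_p(s)=\lim_{j\to\infty}p^{jn(n+1)/2}\vol\{\alpha\in\kappa: Q\circ\alpha\equiv Q_M \bmod p^j\} \]
is a polynomial in $p^{-s}$. It is the mass of the set of isometries in $\kappa$, for a measure invariant under the orthogonal group. With $\det M$ the determinant of the bilinear form, put
\[ \mu_p(L,M,\kappa;s)=D(L)^{-n/2}\,|\det M|_p^{-(m-n-1+s)/2}\,\beta_p(s). \]
For an overlattice $L'$, we define $\mu_p(L',M,\kappa;s)$ using the image of $\kappa$ if $\kappa$ has values in $L'^*/L$. Otherwise we define it to be $0$.
\end{para}

\begin{para}\label{prim}
Embed $L$ primitively in $U=H^{N/2}$, $N>m$, with orthogonal complement $\Lambda$. We use three facts about a lattice $P$ of rank $1\le r\le N$. They hold for all $p$.
\begin{itemize}
\item The primitive embeddings $P\to U\perp H^s$ form at most one orbit under the orthogonal group \cite[\S4]{Kn}.
\item With $k=N/2+s$ and $c=(r+t(P))/2$, their density is
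\[ \beta^{\rm pr}(P;s)=(1-p^{-k})(1+\varepsilon(P)p^{c-k})\prod_{1\le i<c}(1-p^{2i-2k}). \]
\item The embeddings under which $P$ has saturation $P'$ have density $[P':P]^{r+1-2k}\beta^{\rm pr}(P';s)$.
\end{itemize}
The last two go back to Kitaoka; see \cite[\S3]{CY}.

Call $P$ \emph{embeddable} if it embeds primitively in $U$. Its complement $P^\perp$ is then well defined up to isometry, and $P^*/P\cong(P^\perp)^*/P^\perp$. The spaces $\bar P$ and $\overline{P^\perp}$ are orthogonal complements in the split space $\bar U$. Hence they have the same radical and the same $\varepsilon$. Substituting in the formula for $\beta^{\rm pr}$ gives
\begin{equation}\label{virtual}
\xi_p(P^\perp;s)=D(P)^{(N-r-1+s)/2}\,\zeta_p(U;s)\,\beta^{\rm pr}(P;s).
\end{equation}
If $P$ is not embeddable, we take (\ref{virtual}) as the definition of its left side. It then vanishes at $s=0$.

For embeddable $P$, the overlattices of $P$ and those of $P^\perp$ correspond to the same isotropic subgroups. Gluing two corresponding ones gives a self-dual lattice in $U\otimes\Q_p$, which is isometric to $U$. So every overlattice $P'$ of $P$ is embeddable, and $P'^\perp$ runs through the overlattices of $P^\perp$, with $P'^\perp/P^\perp\cong P'/P$. For arbitrary $P$ put
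\[ \hat\xi(P)=\frac{\xi_p'(P^\perp;0)}{\log p}-\sum_{P'\supseteq P}\chi(P'/P)\,\xi_p(P'^\perp). \]
If $P$ is embeddable, we have just seen that
\begin{equation}\label{hatxi}
\hat\xi(P)\log p=\xi_p'(P^\perp;0)-\xi_p(P^\perp)\,\delta_p(P^\perp)\log p.
\end{equation}
\end{para}

\begin{lem}\label{chi}
Let $A_0\subseteq A$ be finite abelian $p$-groups. The sum of $\chi(A/B)$ over the subgroups $B$ with $B\cap A_0=0$ is $\chi(A_0)$ if $A_0\neq0$, and $\length A$ if $A_0=0$.
\end{lem}
\begin{proof}
A group $C$ of rank $k$ has $i(C;s)=|C|^s\prod_{j=0}^{k-1}(1-p^{j-s})$ injections into $(\Q_p/\Z_p)^s$. We have $i'(C;0)=\chi(C)\log p$. Count the homomorphisms on $A$ which are injective on $A_0$ according to their kernel. This gives $\sum_B i(A/B;s)=i(A_0;s)|A/A_0|^s$, an identity of polynomials in $p^s$. Differentiate it at $s=0$.
\end{proof}

Identify $\Lambda^*/\Lambda$ with $L^*/L$ by means of $U$, and put
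\[ \Lambda_\kappa=\{(w,x)\in\Lambda^*\perp M: w\equiv\kappa(x)\}. \]
Let $\mathcal P$ be the set of even lattices $P\supseteq\Lambda_\kappa$ in $\Lambda_\kappa\otimes\Q_p$ in which $\Lambda$ is primitive.

\begin{prop}[Orbit equation and its derivative]\label{orbit}
We have
\begin{align}
\xi_p(L;s)\mu_p(L,M,\kappa;s)&=\sum_{P\in\mathcal P}[P:\Lambda_\kappa]^{-s}\,\xi_p(P^\perp;s),\label{orb1}\\
\sum_{P\in\mathcal P}\hat\xi(P)&=\frac{(\xi_p\mu_p)'(0)}{\log p}-\sum_{L'\supseteq L}\chi(L'/L)\,\xi_p(L')\mu_p(L',M,\kappa).\label{orb2}
\end{align}
The isometries $\alpha:M\to L^*$ in $\kappa$ are partitioned into sets indexed by the embeddable $P\in\mathcal P$. On the set indexed by $P$ we have $L\cap\alpha(M)^\perp\cong P^\perp$, and its mass is proportional to $\xi_p(P^\perp)$.
\end{prop}
\begin{proof}
An isometry $\alpha\in\kappa$ is the same as an embedding $(w,x)\mapsto w+\alpha(x)$ of $\Lambda_\kappa$ in $U\perp H^s$ extending that of $\Lambda$. Its saturation $P$ lies in $\mathcal P$. All primitive embeddings of $\Lambda$ are conjugate. So by Fubini's theorem the $\alpha$ with a given $P$ have density
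\[ [P:\Lambda_\kappa]^{n+1-m-2s}\,\beta^{\rm pr}(P;s)/\beta^{\rm pr}(\Lambda;s). \]
Insert (\ref{virtual}) and $D(P)[P:\Lambda_\kappa]^2=D(L)|\det M|_p^{-1}$. This gives (\ref{orb1}) and the last assertion.

Next consider $\sum_{P\in\mathcal P}\sum_{P'\supseteq P}\chi(P'/P)\xi_p(P'^\perp)$. Fix $P'$, and let $\Lambda'$ be the saturation of $\Lambda$ in $P'$. Apply Lemma \ref{chi} to $\Lambda'/\Lambda\subseteq P'/\Lambda_\kappa$. The coefficient of $\xi_p(P'^\perp)$ is $\length(P'/\Lambda_\kappa)$ if $\Lambda'=\Lambda$, and $\chi(\Lambda'/\Lambda)$ otherwise. The terms of the first kind match the derivative of $[P:\Lambda_\kappa]^{-s}$ in (\ref{orb1}). If $\Lambda'$ corresponds to $L'\supsetneq L$, then (\ref{orb1}) for $L'$ shows that the $\xi_p(P'^\perp)$ with this $\Lambda'$ add up to $\xi_p(L')\mu_p(L',M,\kappa)$. Note that no such $P'$ exists unless $\kappa$ has values in $L'^*/L$. This proves (\ref{orb2}).
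\end{proof}

\begin{para}\label{stable}
Suppose that $\kappa$ contains an isometry $M\to L^*$. We define
\begin{equation}\label{defdelta}
\delta_p(L,M,\kappa)=\frac{\sum_{L'\supseteq L}\chi(L'/L)\xi_p(L')\mu_p(L',M,\kappa)+\sum_{P\in\mathcal P\text{ not embeddable}}\hat\xi(P)}{\xi_p(L)\mu_p(L,M,\kappa)}.
\end{equation}
The first sum vanishes if $L$ is maximal. The second is empty if $\Lambda_\kappa$ is embeddable, that is, if some isometry in $\kappa$ has primitive image in $L^*$.

The latter holds whenever $L=H^n\perp L^\flat$ and $Q\circ\kappa\equiv Q_M\bmod\Z_p$. Indeed, lift $\kappa$ to $\alpha_0:M\to(L^\flat)^*$, and represent the integral form $Q_M-Q\circ\alpha_0$ primitively by $H^n$. By the formula for $\beta^{\rm pr}$, it also holds if $L$ is self-dual and $t(M)<m-n$.
\end{para}

\begin{para}\label{global}
Now let $L,M,\kappa$ be given over $\Z$, with $M$ positive definite. Put
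\[ \mu(L,M,\kappa;s)=2^{-ns/2}\prod_{k=m-n+1}^m\frac{2\pi^{(k+s)/2}}{\Gamma(\frac{k+s}2)}\ \prod_p\mu_p(L,M,\kappa;s). \]
Denote the right side of Main Theorem \ref{main}, 1.\ by $\han(L)$.

Suppose that the compact set of finite adelic isometries $\alpha$ in $\kappa$ is non-empty. By the theorems of Hasse and Witt, each $\alpha$ determines a genus $\alpha^\perp$ of lattices in a fixed rational space of signature $(m-n-2,2)$. Write $\EE$ for the mean over $\alpha$ with respect to the invariant measure, which is the product of the local ones. For almost all $p$ the set $\mathcal P$ has one element, so that $\xi_p\mu_p=\xi_p(\alpha^\perp;s)$ for all $\alpha$. The Archimedean factors satisfy the same equation. At the remaining primes we apply (\ref{hatxi}) and (\ref{orb2}). We obtain
\begin{equation}\label{meanan}
\EE\,\han(\alpha^\perp)=\frac{d}{ds}\log\bigl(\xi(L;s)\mu(L,M,\kappa;s)\bigr)\Big|_{s=0}-\sum_p\delta_p(L,M,\kappa)\log p.
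\end{equation}
\end{para}

\section{Integral models and special endomorphisms}\label{smodels}

\begin{para}
Fix a prime $p$, possibly $2$. A maximal $\Z_{(p)}$-lattice $U$ of signature $(N-2,2)$, $N\ge3$, has an integral model $\cM(U)$ over $\Z_{(p)}$. We suppress the level away from $p$. The model carries the line bundle $\omega$ and the Kuga--Satake abelian scheme $A$, with a right action of the Clifford algebra $C(U)$. We use the following results from \cite[\S4]{AGHM} and \cite[\S6]{HMP}, which rest on \cite{Kis,KM}. In (M2)--(M4), $U$ is self-dual, and $\cM(U)$ is then smooth.
\begin{itemize}
\item[(M1)] An embedding $U_1\subset U_2$ induces a finite morphism $\cM(U_1)\to\cM(U_2)$. It pulls $\omega$ back to $\omega$, and $A_2$ back to $A_1\otimes_{C(U_1)}C(U_2)$.
\item[(M2)] The $\ell$-adic and crystalline realizations of $U$ are direct summands of those of $\End(A)$. A quasi-endomorphism is \emph{special} if its realizations lie in these summands. On a connected base it suffices to check one realization at one point. The form $Q(y)=y\circ y$ on special quasi-endomorphisms is positive definite.
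\item[(M3)] At an $\overline\F_p$-point the crystalline realization is $\cV\cong U\otimes W$, where $W=W(\overline\F_p)$. Its Frobenius is $F=b\sigma$, where $b\in\SO(\cV[1/p])$ has elementary divisors $p,1,\dots,1,p^{-1}$. The tangent space is $\Hom(\Fil^1,\Fil^0/\Fil^1)$, where $\Fil^1\subset\cV/p\cV$ is an isotropic line and $\Fil^0=(\Fil^1)^\perp$. An element of $\cV^{F=1}\subset\End(A[p^\infty])$ reduces into $\Fil^0$. If it deforms along a tangent vector, it is orthogonal to the image of that vector.
\item[(M4)] The deformation locus of a special endomorphism $y\ne0$ is a Cartier divisor, namely a branch of a special divisor. Let $I$ be its ideal. Pairing with the horizontal extension of the de Rham realization of $y$ is an isomorphism from the restriction of $\omega$ to $I/I^2$ \cite[\S6.5]{HMP}.
\end{itemize}
\end{para}

\begin{para}\label{defmodel}
A \emph{hull} of a lattice $L\subset V$ is a self-dual $\Z_{(p)}$-lattice $U$ of rank $N>m$ which contains $L_{(p)}$ primitively, with positive definite complement $\Lambda$. Hulls exist by Lemma \ref{hull}. For lattices $L_1,\dots,L_k$ in $V$ with hulls $U_i$, let $\cX=\cX(L_1,\dots,L_k)$ be the normalization of $\prod\cM(U_i)$ in $X$. Let $\omega_{L_i}$ be the pullback of $\omega$ from the $i$-th factor. The elements of $\Lambda_i\otimes\Q$ are special quasi-endomorphisms of $A_i$ over $X$, and hence over $\cX$ by normality.

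Apply \cite[Theorem 5.2.11]{MP} to the sum of the Kuga--Satake representations. It shows that $\cX$ is open in a normal projective $\Z_{(p)}$-scheme $\cX^*$ whose generic fibre is the Baily--Borel compactification $X^*$. The boundary is flat, of relative dimension at most $1$. In particular $\cX$ is dense in the special fibre. The scheme $\cX^*$ is finite over $\prod\cX^*(L_i)$.

On $\cM(U)$ a positive power of $\omega$ is a power of the Hodge bundle of $A$, because on the compact dual the two differ by a power of the spinor norm (cf.\ \cite[section 11]{H}). So a power of $\omega_L$ extends to an ample bundle on $\cX^*(L)$. We treat $\omega_L$ as a $\Q$-line bundle there.
\end{para}

\begin{lem}\label{indep}
The pair $(\cX^*(L),\omega_L)$ depends only on $L_{(p)}$ and $K$. The bundles $\omega_L$ are compatible with primitive embeddings of lattices. Translation by $g\in G(\Af)$ pulls $\omega_L$ back to $\omega_{gL}$.
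\end{lem}
\begin{proof}
Write two hulls as $U_i=L_{(p)}\oplus C_i$. Extend both forms to $L_{(p)}\oplus C_1\oplus C_2$ by choosing a pairing $C_1\times C_2\to\Z_{(p)}$. Take it close, in the real topology, to the pairing of the projections to $V$. Then the complement of $V$ is positive definite. A hull $U_3$ of this lattice contains $U_1$ and $U_2$. By (M1), all three give the same $(\cX(L),\omega_L)$. By normality and density, $\cX^*(L)$ is the Proj of the ring of those modular forms on $X^*$ which are integral on $\cX(L)$. This proves the first claim. The second follows, since a hull of the larger lattice is a hull of the smaller one.

The third claim holds for $g\in G(\Q)$ by transport of structure. It holds for $g$ prime to $p$ because such Hecke operators act on $\cM(U)$. It holds in general by weak approximation.
\end{proof}

One lattice serves as a hull at almost all primes. So the local models glue to projective models over $\Z$, for which we keep the notation.

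The next lemma adapts arguments of Ogus \cite{Og}; compare \cite[\S7]{HMP} and, for odd $p$, \cite{HP}. We give a proof because we need the sharp bound in 2.\ also for $p=2$.

\begin{lem}\label{dim}
Let $U$ be self-dual of rank $N$, and let $Y$ be an irreducible subvariety of $\cM(U)_{\overline\F_p}$. Let $\rho$ be the rank of the group of special endomorphisms at its geometric generic point.
\begin{enumerate}
\item If $A$ is not supersingular at this point, then $\dim Y\le N-2-\rho$.
\item If $A$ is supersingular there and $U_p\cong H^{N/2}$, then $\dim Y\le N/2-2$.
\end{enumerate}
\end{lem}
\begin{proof}
Replace $Y$ by a smooth connected \'etale $Y$-scheme over which the endomorphism ring $E$ of the geometric generic fibre is defined. Choose a closed point with the generic Newton polygon, at which no element of $E\setminus pE$ kills $A[p]$. At this point let $T=\cV^{F=1}$ and $T'=T\cap(E\otimes\Z_p)$. Then $T'$ is saturated in $T$, of rank at least $\rho$. In the supersingular case $E$ has maximal rank, so $T'=T$. By (M3) we have $\dim Y\le N-2-c$, where $c$ is the dimension of the span of $T'$ in $\Fil^0/\Fil^1$. Note that $A$ is supersingular if and only if all slopes of $\cV$ vanish.

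1. The Newton polygon lies above the Hodge polygon and has integral break points. So its negative slopes add up to $-1$ and its positive slopes to $1$. The Newton--Hodge decomposition \cite[Theorem 1.6.1]{Katz} gives
\begin{equation}\label{NH}
\cV=\cV^-\oplus(T\otimes W)\oplus\cV^+.
\end{equation}
Here $T$ is self-dual, $\cV^-$ is dual to $\cV^+$, and $F\cV^+$ has colength one in $\cV^+$. The non-degenerate subspace $T\otimes\overline\F_p$ of $\Fil^0$ meets $\Fil^1$ trivially. Hence $c\ge\rho$.

2. Put $\cV_j=F^j\cV$. We claim that $\ip{\cV_i,\cV_j}\subseteq p^{-1}W$ for all $i,j$. Otherwise let $k+1\ge2$ be the least value of $|i-j|$ for which this fails. Write $\cV_1=We+(\cV_1\cap\cV)$ and $\cV_{-1}=We'+(\cV_{-1}\cap\cV)$. By the minimality of $k$ we have $\ip{F^{k-1}e,e'}\notin p^{-1}W$.

Take $x\in\cV$ with $\ip{x,e'}\notin W$. Then $Fx\notin\cV$, so $Fx=ae+y$ with $a$ a unit and $y\in\cV$. The vector $x'=pF^kx$ lies in $\cV^*=\cV$, and
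\[ \ip{x',e'}=\sigma^{k-1}(a)\,p\ip{F^{k-1}e,e'}+p\ip{F^{k-1}y,e'}\notin W. \]
By iteration, $(pF^k)^jx$ does not tend to $0$. This is impossible, as all slopes vanish. The claim follows.

Thus $\sum_{j\ge0}\cV_j$ is an $F$-stable lattice on which $pQ$ is integral. Its dual is $T\otimes W$. Let $a$ be the length of $\cV/(T\otimes W)$. Then $c\ge N-a-1$, so $\dim Y\le a-1$. Moreover $pT^*\subseteq T$, so $2a\le N$.

Suppose that $2a=N$. Then $(T^*,pQ)$ is self-dual. In its reduction, $\cV$ and $F\cV$ define Frobenius conjugate maximal isotropic subspaces which meet in codimension one. So Frobenius interchanges the two families of such subspaces, and $T\otimes\Q_p$ has non-trivial discriminant. But $\det b=1$, so this discriminant is that of $U_p$. This contradiction shows that $a\le N/2-1$.
\end{proof}

\begin{prop}\label{flat}
Assume that $m\ge3$ and that $L_p$ contains $H$. Let $U$ be a hull with complement $\Lambda$. At every geometric generic point of $\cX(L)_{\F_p}$, the space of special quasi-endomorphisms of $A$ is $\Lambda\otimes\Q$.
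\end{prop}
\begin{proof}
The components of the special fibre have dimension $m-2$ and are finite over $\cM(U)$. Supersingularity does not depend on the hull, by (M1) and the proof of Lemma \ref{indep}. Split off from $L_{(p)}$ a binary lattice whose completion is $H$, and apply Lemma \ref{hull} to the rest. This gives a hull with completion $H^{m-1}$. By Lemma \ref{dim}, 2., its supersingular locus has dimension at most $m-3$. So no component is supersingular. Now Lemma \ref{dim}, 1., applied to $U$, gives $\rho\le N-m$.
\end{proof}

\section{Heights for the Petersson metric, special cycles}\label{sheights}

We work directly on $\cX^*$ and use monotonicity in place of estimates at the boundary. The interpretation of these heights as energies is due to Berman and Freixas i Montplet \cite{BF}.

\begin{para}\label{defht}
Let $\mathcal A=\omega_L^k$ be very ample, with a Fubini--Study metric $\|\cdot\|_0$ of curvature $\theta$. Write the Petersson metric as $\|\cdot\|_0e^{-\varphi}$, and let $\theta_\varphi=k\Omega$ be its curvature. The function $\varphi$ tends to $-\infty$ at the boundary. So $\varphi_j=\max(\varphi,-j)$ defines a continuous semipositive metric on $X^*$. For this metric, a subvariety $Y\subseteq X^*$ of dimension $e$ has height
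\[ \hgt_j(Y)=\hgt_{\|\cdot\|_0}(Y)+\sum_{i=0}^e\int_Y\varphi_j\,\theta_{\varphi_j}^i\theta^{e-i}. \]

Assume that $Y$ meets $X$. On a suitable resolution of $Y$, the function $\varphi$ and its derivatives have log-log growth (\cite[Proposition 2.24, Theorem 6.3]{BKK2}; cf.\ \cite[section 10]{H}). Hence the measure $\theta_\varphi^i\theta^{e-i}$ on $Y\cap X$ has the full mass $\int_Y\theta^e$, and $\varphi$ is integrable for it. This measure agrees with $\theta_{\varphi_j}^i\theta^{e-i}$ on $\{\varphi>-j\}$. So both give the complement of this set the same mass, which is $o(1/j)$. It follows that the measures converge in total variation, and that $\hgt_j(Y)$ converges to the same expression with $\varphi$ in place of $\varphi_j$.

We put $\hgt(Y)=k^{-e-1}\lim_j\hgt_j(Y)$. This is the height of \cite{BKK1,H}. Mixed intersection numbers are defined by the same limit on $\cX^*(L_0,\dots,L_d)$. Two bundles $\omega_L$, $\omega_{L'}$ differ by a vertical $\Q$-divisor. Therefore $h(L)-h(L')$ is a rational combination of the $\log\ell$ with $L_\ell\ne L'_\ell$.
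\end{para}

\begin{prop}\label{induction}
Let $V$ be non-exceptional, $m\ge3$. Let $\psi$ be a rational section of $\omega^c$, $c\in\Z$, which is non-zero on every component of $X$. With the divisor taken on $\cX^*(L)$, we have
\[ c\cdot\hgt(X^*)=\hgt(\Div\psi)-\int_X\log\|\psi\|\,\Omega^d. \]
\end{prop}
\begin{proof}
The boundary of $X^*$ contains no divisor. By linearity we may assume that $\psi$ is a regular section of $\mathcal A$. Put $v_i=\max(\log\|\psi\|_0,-i)$. Let $a_{ij}$ be the intersection number of $d+1$ copies of $\mathcal A$, one with weight $v_i$ and the others with weight $\varphi_j$. Thus
\[ a_{ij}=\hgt_j(X^*)+\int(v_i-\varphi_j)\,\theta_{\varphi_j}^d. \]
All the metrics are semipositive, so $a_{ij}$ decreases in $i$ and in $j$. Hence its two iterated limits agree. The induction formula for continuous metrics \cite{CT} gives $\lim_ia_{ij}=\hgt_j(\Div\psi)$. In the other order, \ref{defht} and monotone convergence give $\lim_j\hgt_j(X^*)+\int_X\log\|\psi\|\,\theta_\varphi^d$.
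\end{proof}

\begin{para}
The special cycle $Z=Z(L,M,\kappa)$ is a sum over the $K$-orbits of adelic isometries $\alpha\in\kappa$. Each orbit contributes the push-forward of a translate of the Shimura variety of $\alpha^\perp$, whose level is the stabilizer of $\alpha$ in $K$. Its volume is inversely proportional to the measure of this stabilizer, and so is proportional to the measure of the orbit. By Lemma \ref{indep} and the projection formula,
\begin{equation}\label{meanh}
\hgt(Z)=\vol(Z)\cdot\EE\,h(\alpha^\perp).
\end{equation}
If $M$ is generated by one vector of norm $q$, we write $Z(q,\kappa)$ and $\mu(L,q,\kappa;s)$.
\end{para}

\section{Vertical special divisors and change of lattice}\label{schange}

\begin{para}\label{vert}
Let $0\neq\nu\in L_p^*/L_p$. Choose a hull $U$ with complement $\Lambda$, and $w\in\Lambda\otimes\Q$ with $\nu+w\subset U_p$. Let $Z_L(\nu)$ be the closed subscheme of $\cX(L)_{\Z_{(p)}}$ on which the quasi-endomorphism $w$ is $p$-integral. Its generic fibre is empty, since $w\notin U_p$. By (M4) it is an effective Cartier divisor. It does not depend on the choices, because in a common hull two choices of $w$ differ by an element of $\Lambda$. The definition and (M4) give:
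\begin{itemize}
\item[(V1)] $Z_L(a\nu)=Z_L(\nu)$ for $a\in\Z_p^\times$, and $Z_L(\nu)=0$ unless $Q(\nu)\in\Z_p$.
\item[(V2)] $Z_L(\nu_1)\cap Z_L(\nu_2)\subseteq Z_L(\nu_1+\nu_2)$ as schemes, if $\nu_1+\nu_2\ne0$.
\item[(V3)] The bundle $\omega_L(Z_L(\nu))$ is trivial on $Z_L(\nu)$.
\end{itemize}
\end{para}

\begin{prop}\label{distribution}
Let $L'\subseteq L$ have $p$-power index. On $\cX(L,L')_{\Z_{(p)}}$ we have
\[ Z_L(\nu)=\sum_{\nu'\in(\nu+L)/L'}Z_{L'}(\nu')\quad(\nu\ne0),\qquad \omega_{L'}=\omega_L\Bigl(\sum_{0\ne\nu'\in L/L'}Z_{L'}(\nu')\Bigr). \]
\end{prop}
\begin{proof}
By transitivity we may assume that the index is $p$. Choose a hull $U$ of $L$ with $U_p\cong H^{N/2}$ and complement $\Lambda$. Extending the character of $L$ with kernel $L'$, we find a sublattice
\[ U'=\{x\in U:\ip{x,v}\equiv0\bmod p\}\quad\text{with}\quad U'\cap V=L'_{(p)}. \]
Let $B$ be a positive definite binary $\Z_{(p)}$-lattice with $B_p\cong H$, and let $e,f$ be a hyperbolic basis of $B_p$. Put $U_1=U\perp B$. Let $U_2$ be its $p$-neighbour along the isotropic vector $z=v+e-Q(v)f$, so that
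\[ U_{2,p}=\Z_p\,z/p+\{x\in U_{1,p}:\ip{x,z}\equiv0\bmod p\}. \]
Then $U_2$ is a hull of $U'$. For $\tau\in U/U'$ choose $b_\tau\in B$ with $\tau+b_\tau\subset U_2$, taking $b_0=0$. On the normal scheme $\mathcal Y=\cX(U,U')$ the Kuga--Satake schemes $A_1$ and $A_2$ are $p$-isogenous. By (M2) they have the same special quasi-endomorphisms.

\emph{Claim 1. At the geometric generic point of a component $Y$ of $\mathcal Y_{\F_p}$, all special quasi-endomorphisms lie in $B\otimes\Q$.}

The variety $Y$ has dimension $N-2$ and is finite over $\cM(U)\times\cM(U_2)$. If it were supersingular, Lemma \ref{dim}, 2.\ would give $\dim Y\le(N/2-2)+(N/2-1)$, which is absurd.

Consider the fibre of $\mathcal Y\to\cM(U_1)$ over a closed point which is not supersingular. At each point of the fibre the isogeny identifies $\cV_2[1/p]$ with the fixed isocrystal $\cV_1[1/p]$; one sees this by lifting the point to characteristic $0$. The degree of the isogeny is fixed, so $\cV_2$ lies between two fixed multiples of $\cV_1$. By (\ref{NH}), $\cV_2$ is determined by a $\Z_p$-lattice $T$ and an $F$-stable lattice in $\cV_1^+[1/p]$. On $\cV_1^+$ the map $F$ is topologically nilpotent with cokernel of length one, so the $F$-stable lattices are the $F^j\cV_1^+$. This leaves finitely many possibilities for $\cV_2$.

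Each of them determines the Dieudonn\'e module of $A_2$ up to a power of $p$. Indeed, $C(U_2)$ is an Azumaya algebra, so $\cV_2$ and the right action of $C(U_2)$ generate all $W$-linear endomorphisms of that module. As $\cM(U_2)$ is finite over a Siegel moduli space, the fibre is finite. Hence the image of $Y$ in $\cM(U_1)$ has dimension $N-2$. Lemma \ref{dim}, 1.\ gives $\rho\le2$, which proves Claim 1.

Let $y\ne0$ be a special quasi-endomorphism at a closed point of $\mathcal Y$, orthogonal to $B$. In the spectrum of the complete local ring, write $Z_i(y)$ for the locus where $y$ is $p$-integral on $A_i$.

\emph{Claim 2. $Z_1(y)=\sum_{\tau\in U/U'}Z_2(y+b_\tau)$.}

The ring is normal, and by Claim 1 none of these Cartier divisors has a vertical component. In characteristic $0$ each of them is empty or a branch of a special divisor, hence reduced. At a point of characteristic $0$ on any of them, $y$ has a $p$-adic realization $y_p\in U_p\otimes\Q_p$. The point lies on $Z_1(y)$ if and only if $y_p\in U_p$. It lies on $Z_2(y+b_\tau)$ if and only if $y_p\in\tau+U'_p$. This proves Claim 2.

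Now pull back along $\cX(L,L')\to\mathcal Y$, and note that $U/U'=L/L'$. For $y=w$ as in \ref{vert}, Claim 2 is the first formula. For the second take $0\neq y\in\Lambda\cap U'$. Then $\cX(L,L')$ maps into both $Z_1(y)$ and $Z_2(y)$. By (M4) their invertible ideals pull back to $\omega_L$ and $\omega_{L'}$. These two identifications agree in characteristic $0$, where both are the pairing with $y$. The terms with $\tau\ne0$ pull back to the $Z_{L'}(\nu')$ with $0\ne\nu'\in L/L'$. So Claim 2 gives $\omega_L=\omega_{L'}(-\sum Z_{L'}(\nu'))$.
\end{proof}

\begin{prop}\label{mixed}
Assertion 3.\ of the Main Theorem holds.
\end{prop}
\begin{proof}
We work on the model $\cX^*$ of the family of all overlattices of $L$, and write bundles additively. For $\nu\in L^*/L$ we define arithmetic $\Q$-divisors $Z(\nu)$. Put $Z(0)=-\overline\omega_L$. If $\nu$ is isotropic of prime power order $p^a>1$, let $Z(\nu)$ be the vertical $\Q$-Cartier divisor
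\[ Z(\nu)=(\omega_{L+\Z p\nu}-\omega_{L+\Z\nu})/(p^a-p^{a-1}). \]
In all other cases put $Z(\nu)=0$. By Proposition \ref{distribution} and (V1), $Z(\nu)$ extends $Z_L(\nu)$. Since $\cX$ is dense in every fibre,
\begin{equation}\label{sumZ}
-\overline\omega_{L'}=\sum_{\nu\in L'/L}Z(\nu)\qquad\text{for all }L'\supseteq L.
\end{equation}

For non-zero $p$-primary classes $\nu$, $\nu_1$, $\nu_2$ and $\nu_3=\nu_1+\nu_2$ we claim:
\begin{itemize}
\item[(a)] $Z(\nu)+\omega_L$ is numerically trivial on the support of $Z(\nu)$.
\item[(b)] $Z(\nu_3)\ge\min(Z(\nu_1),Z(\nu_2))$. The minimum is formed on the normalized blow-up of the intersection of $kZ(\nu_1)$ and $kZ(\nu_2)$, for sufficiently divisible $k$.
\end{itemize}
Both statements are preserved by pullback. So, to prove them, we may replace $L$ by $L\perp E_8$ and assume $d\ge8$. The boundary then has codimension at least $2$ in each component of a fibre. A bundle which is trivial away from the boundary is trivial on the normalization of that component. Thus (V3) implies (a). The fibres of the blow-up have dimension at most $1$, so none of its vertical prime divisors lies over the boundary. Thus (V2) implies (b).

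By (b) and symmetry, the three pairwise minima of the $Z(\nu_i)$ are one divisor $E$. On a suitable model we have $Z(\nu_i)=E+Z_i'$ with pairwise disjoint effective $Z_i'$. By (a),
\[ Z(\nu_1)\cdot\bigl(Z(\nu_2)-Z(\nu_3)\bigr)=E\cdot\bigl(Z(\nu_2)-Z(\nu_3)\bigr)+Z_1'\cdot(Z_2'-Z_3') \]
is numerically zero. The left side also vanishes numerically if $\nu_2$ or $\nu_3$ is $0$, by (a), and trivially if $\nu_1=0$.

Put $I(\nu_0,\dots,\nu_d)=(-1)^{d+1}\widehat{\deg}(Z(\nu_0)\cdots Z(\nu_d))/\vol(X)$. This vanishes unless all $\nu_i$ are $p$-primary for one prime $p$. On $p$-primary tuples it is invariant under elementary operations, as just shown, and under multiplication by units. Hence it is invariant under $\mathrm{GL}_{d+1}(\Z_p)$, and depends only on the group $A$ generated by the tuple. If $A$ is not isotropic, then some $\nu_i$ or $\nu_i+\nu_j$ is not isotropic, so $I(A)=0$.

Let $J(L'')$ be $I(L''/L)$ times the number of generating $(d+1)$-tuples of $L''/L$, and $0$ if there is none. Multiplying out (\ref{sumZ}) gives
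\[ h(L_0,\dots,L_d)=\sum_{L''\supseteq L}P(L'')J(L''),\qquad h(L'')=\sum_{L\subseteq L'\subseteq L''}J(L'). \]
M\"obius inversion of the second equation finishes the proof.
\end{proof}

\section{Borcherds products and the error term}\label{sborch}

\begin{para}
Let $L$ have rank $m\ge3$. Let $f$ be a weakly holomorphic modular form of weight $2-m/2$ for the conjugate Weil representation of $L$. Denote its coefficients by $c(q,\kappa)$ and its regularized theta lift by $\Phi(f)$. We use the following results.
\begin{itemize}
\item[(B1)] Let $L_p$ be maximal and let the $c(q,\kappa)$ be sufficiently divisible integers. Then there is a rational section $\psi(f)$ of $\omega^{c(0,0)}$ on $\cM(L_{(p)})$ with
\[ -\log\|\psi(f)\|^2=\Phi(f),\qquad\Div\psi(f)=\sum_{q>0,\kappa}c(-q,\kappa)\mathcal Z(q,\kappa) \]
\cite[Theorem A]{HMP}. A point of $\mathcal Z(q,\kappa)$ carries a special quasi-endomorphism whose $\ell$-adic realization lies in $\kappa+L_\ell$ for all $\ell\ne p$.
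\item[(B2)] Take a finite family of rational numbers $c(-q,\kappa)=c(-q,-\kappa)$, indexed by $q\ge0$ with $q\equiv Q(\kappa)\bmod\Z$. It comes from such an $f$ if and only if $\sum c(-q,\kappa)a(q,\kappa)=0$ for the coefficients $a$ of every holomorphic form of weight $m/2$ for the Weil representation \cite[Theorem 3.1]{Bo2}. Both spaces of forms have bases with integral coefficients \cite{McG}.
\item[(B3)] Let $V$ be non-exceptional. Then $\vol Z(q,\kappa)=\mu(L,q,\kappa;0)\vol(X)$. The numbers $-\mu(L,q,\kappa;0)$ are the coefficients of a holomorphic form $E_L$ of weight $m/2$. Its constant term is $1$ at $\kappa=0$ and $0$ elsewhere. Moreover
\[ \frac1{2\vol(X)}\int_X\Phi(f)\,\Omega^d=-\sum_{q>0,\kappa}c(-q,\kappa)\,\mu'(L,q,\kappa;0). \]
\item[(B4)] A holomorphic modular form of positive weight and of level prime to $p$ vanishes if all its Fourier exponents lie in $p\Z_{(p)}$ \cite[Lemma B.1]{H}.
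\end{itemize}
Statement (B3) is \cite[Theorems I and II]{Ku}, in the form used in \cite[section 11]{H}. Indeed, as $\operatorname{Im}\tau\to\infty$, the $q$-th coefficient of Kudla's Eisenstein series at $m/2-1+s$ tends to
\begin{equation}\label{coeff}
-\frac{(2\pi)^{m/2}q^{m/2-1}(\pi q)^{s/2}}{\Gamma(\frac{m+s}2)\sqrt{[L^*:L]}}\prod_p\beta_p(s)=-\mu(L,q,\kappa;s).
\end{equation}
\end{para}

\begin{para}\label{error}
Fix $p$ and a $\Q$-linear map $\lambda:\R\to\Q$ with $\lambda(\log\ell)=0$ for all primes $\ell\ne p$. We write $a\equiv b$ if $\lambda(a)=\lambda(b)$, and we put $t(L)=t(L_p)$. The \emph{error term} is
\[ e(L)=\lambda\bigl(h(L)-\han(L)\bigr). \]
By \ref{defht} it depends only on $L_{(p)}$. By weak approximation it therefore depends only on the isometry classes of $V$ and $L_p$. For $q>0$ put $e(q,\kappa)=\mu(L,q,\kappa;0)\,\EE\,e(\alpha^\perp)$, with the mean taken over $Z(q,\kappa)$. We read such products as $0$ if the cycle is empty.

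Let $V$ be non-exceptional, $m\ge3$, and let $L_p$ contain $H$. Then we have
\begin{multline}\label{rankone}
\mu(L,q,\kappa;0)\,\EE\,\han(\alpha^\perp)\equiv\mu'(L,q,\kappa;0)+\mu(L,q,\kappa;0)\frac{\xi'(L;0)}{\xi(L;0)}\\
-\log p\sum_{L'}\chi(L'/L)\frac{\xi_p(L')}{\xi_p(L)}\,\mu(L',q,\kappa;0),
\end{multline}
where $L'$ runs through the overlattices of $p$-power index. For a non-empty cycle this follows from (\ref{meanan}) and \ref{stable}. If $q-Q(\kappa)\notin\Z$, all terms vanish. In the remaining case $\beta_\ell(0)=0$ for some prime $\ell$, and $\ell\ne p$ by \ref{stable}. So all $\mu(L',q,\kappa;0)$ vanish. If finitely many factors $\beta_{\ell'}$ are removed from (\ref{coeff}), its value at $0$ is rational, by the classical evaluation of Dirichlet $L$-values. Hence $\mu'(L,q,\kappa;0)\in\Q\log\ell$, and (\ref{rankone}) holds again.
\end{para}

\begin{prop}\label{key}
Let $V$ be non-exceptional, $m\ge3$, and let $L_p$ contain $H$. Assume that $e(L^\flat)=0$ for all lattices $L^\flat$ of signature $(m-3,2)$ with $t(L^\flat)\le t(L)$. Then $e(L)=0$, and $e(q,\kappa)=0$ for all $q>0$ and all $\kappa$ which are not $p$-primary.
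\end{prop}
\begin{proof}
If $L^*/L$ is a $p$-group, the second assertion is empty, and we may shrink $L$ away from $p$. So we assume that it is not a $p$-group.

Let $L^\sharp_{(p)}\supseteq L_{(p)}$ be as in Lemma \ref{minimal}. Choose a $\Z$-lattice $\Lambda$ whose localization at $p$ is the complement of $L_{(p)}$. Define the $\Z$-lattice $L^\sharp$ by $L^\sharp_\ell=L_\ell\perp\Lambda_\ell$ for $\ell\neq p$. Call a class $\nu\in(L^\sharp)^*/L^\sharp$ \emph{good} if its component in $L_\ell^*/L_\ell$ is non-zero for some $\ell\ne p$. Let $S$ be the set of indices $(q,\nu)$ with $q=0$, or with $q>0$ and $\nu$ good. On $S$ define $e^\sharp(0,0)=-e(L)$, $e^\sharp(0,\nu)=0$ for $\nu\ne0$, and
\[ e^\sharp(q,\nu)=\sum_{\kappa,w}e(q-Q(w),\kappa)\qquad(q>0). \]
The sum is over $\kappa\in L^*/L$ and $w\in\Lambda^*$ with $\kappa+w\subset\nu$ and $Q(w)<q$.

\emph{Relations from Borcherds products.} Let $f$ be a form for $L^\sharp$ as in (B1), with $c(-q,\nu)=0$ whenever $q>0$ and $\nu$ is not good. We show that
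\begin{equation}\label{relation}
\sum_{(q,\nu)\in S}c(-q,\nu)\,e^\sharp(q,\nu)=0.
\end{equation}
The theta function of $L\perp\Lambda$ factors. So $\Phi(f)|_X=\Phi(f_L)$, where $f_L$ is the contraction of $f$ with the theta series of $\Lambda$. Its coefficients are
\[ c_L(q,\kappa)=\sum_{w\in\Lambda^*}c(q-Q(w),\kappa+w), \]
where $c$ is extended by zero outside $(L^\sharp)^*$. If $\kappa$ is $p$-primary, then $\kappa+w$ is never good, so only $w=0$ contributes to $c_L(0,\kappa)$. Thus $c_L(0,0)=c(0,0)$. Since $L_p^\sharp$ is maximal, $c_L(0,\kappa)=0$ for all other $p$-primary $\kappa$. Pairing $f_L$ with the form $E_{L'}$ of an overlattice $L'\supseteq L$ of $p$-power index therefore gives
\[ \sum_{q>0,\kappa}c_L(-q,\kappa)\,\mu(L',q,\kappa;0)=c(0,0). \]
Summing (\ref{rankone}) against the $c_L(-q,\kappa)$, we obtain
\begin{equation}\label{both}
\sum_{q>0,\kappa}c_L(-q,\kappa)\bigl(\mu(L,q,\kappa;0)\,\EE\,\han(\alpha^\perp)-\mu'(L,q,\kappa;0)\bigr)\equiv c(0,0)\,\han(L).
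\end{equation}

If $\nu$ is good, the quasi-endomorphism at a point of $\mathcal Z(q,\nu)$ is not orthogonal to $V_\ell$ for some $\ell\neq p$. Apply Proposition \ref{flat} to a hull of $L^\sharp$. It shows that no component of $\cX(L)_{\F_p}$ maps into the image of $\mathcal Z(q,\nu)$. Hence the divisor of $\psi(f)|_X$ on $\cX^*(L)$ has no component above $p$. Its generic fibre is $\sum c_L(-q,\kappa)Z(q,\kappa)$. Now Proposition \ref{induction}, (\ref{meanh}) and (B3) give (\ref{both}) with $h$ in place of $\han$. The difference of the two equations is (\ref{relation}).

\emph{A lacunary modular form.} By (B2) and (\ref{relation}), $e^\sharp$ satisfies every linear relation that holds among the coefficients, with index in $S$, of the holomorphic forms for $L^\sharp$. So there is a holomorphic form $g=(g_\nu)$ whose coefficients on $S$ are $e^\sharp$. We claim that $g_\nu=0$ for all good $\nu$.

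If $L_p^\sharp$ is self-dual, then $g_\nu$ has level prime to $p$. By Lemma \ref{minimal}, 1.\ and our assumption, $e^\sharp(q,\nu)=0$ when $q$ is a $p$-adic unit. So the claim follows from (B4).

Otherwise $p=2$, and the $2$-part of the discriminant group is $\{0,\nu_2\}$, where $4Q(\nu_2)$ is odd. Let $\nu$ be good of odd order. By Lemma \ref{minimal}, 2.\ and our assumption, $g_{\nu+\nu_2}=0$. Let $k$ be the odd part of the level. The matrix $\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$, suitably lifted, acts trivially on the odd tensor factor of the Weil representation. On the factor at $2$ it acts by the Fourier conjugate of $\operatorname{diag}(1,\pm i)$, whose entries are all non-zero. Hence $g_\nu=0$ as well, and the claim is proved.

Transform $g_\nu$, for a good $\nu$, by $\tau\mapsto-1/\tau$. The constant term of the result is a non-zero multiple of $e^\sharp(0,0)$. Thus $e(L)=0$.

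\emph{Separating the terms.} We have shown that $e^\sharp=0$ for every choice of $\Lambda$. Let $q>0$, and let $\kappa$ not be $p$-primary. The projection $(L_p^\sharp)^*\to L_p^*$ is surjective. So there is $w_0\in\Lambda\otimes\Q$ with $\kappa+w_0\subset(L_p^\sharp)^*$. Shrink $\Lambda$ away from $p$ until $w_0\in\Lambda^*$. Shrink it further, until every other $w\in\Lambda^*$ which is congruent to $w_0$ modulo all $\Lambda_\ell$, $\ell\neq p$, has $Q(w)>q+Q(w_0)$. The sum defining $e^\sharp(q+Q(w_0),\kappa+w_0)$ then consists of the single term $e(q,\kappa)$.
\end{proof}

\section{The arithmetic volume for an arbitrary lattice}\label{sproof}

\begin{proof}[Proof of Main Theorem \ref{main}]
Assertion 2.\ is Proposition \ref{positive}, and 3.\ is Proposition \ref{mixed}. Assertion 4.\ follows from 1., (\ref{meanan}) and (\ref{meanh}). For its last sentence use \ref{stable}, noting that a maximal $\Z_p$-lattice of rank $m\ge2n+3$ contains $H^n$.

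It remains to prove 1. The logarithms of the primes are linearly independent over $\Q$. So a real number killed by all the maps $\lambda$ of \ref{error}, for all $p$, is zero. We therefore fix $p$ and $\lambda$, and show that $e(L)=0$ for all $L$.

\medskip
STEP 1: \textbf{$t(L)=0$, and $m=2$ or $V$ exceptional.}
The model of $H\perp H=(M_2(\Z),\det)$ classifies pairs of elliptic curves. Let $\mathcal E_1,\mathcal E_2$ be their Hodge bundles, with the metric given by $\|\Delta\|=|\Delta|(4\pi y)^6$. Borcherds' product formula \cite[Theorem 13.3]{Bo1} for the constant form $1$ gives
\[ \Phi(1)=-\log\bigl(4\pi e^{-\gamma}y_1y_2\,|\Delta(\tau_1)\Delta(\tau_2)|^{1/6}\bigr). \]
By (B1) the corresponding section trivializes a power of $\omega$ over $\Z$, and $\Delta$ trivializes $\mathcal E_i^{12}$. So $\omega\cong\mathcal E_1\otimes\mathcal E_2$ up to torsion, with the square of the metric divided by $4\pi e^\gamma$. Put $C=\frac12\log(4\pi e^\gamma)$.

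Let $m=2$. Embed $L$ primitively in $H\perp H$. Both elliptic curves have multiplication by the even Clifford algebra of $L$. This is an order, maximal at $p$, in an imaginary quadratic field. Let $-D_0$ be the discriminant of the field and $\eta$ its character. Isogenies of degree prime to $p$ change the Faltings height only by elements of $\ker\lambda$. The Chowla--Selberg formula \cite{CS} and the functional equation therefore give
\[ h(L)\equiv-\frac{L'(0,\eta)}{L(0,\eta)}-\frac{\log D_0}2+C=\frac{L'(1,\eta)}{L(1,\eta)}+\frac{\log D_0-\log\pi-\gamma}2\equiv\han(L). \]

On the modular curve, the theorem of Bost and K\"uhn \cite{Kuehn} states that
\[ c_0:=\widehat{\deg}(\overline{\mathcal E}^2)/\deg\mathcal E=-\tfrac12-\zeta'(-1)/\zeta(-1). \]
If $V$ is split of dimension $4$, we may take $L=H\perp H$. Expanding $(\overline{\mathcal E}_1+\overline{\mathcal E}_2)^3$ gives $h(L)=3(c_0+C)$. If $V$ is isotropic of dimension $3$, we may take $L=H\perp\ip{-a}$ with $a$ prime to $p$. The curve then classifies cyclic $a$-isogenies. These identify $\mathcal E_1$ with $\mathcal E_2$ over $\Z_{(p)}$, and scale the metric by a power of $a$. Hence $h(L)\equiv2(c_0+C)$.

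In both cases the definition of $\xi$ gives
\[ \han(L)\equiv(m-1)\Bigl(\frac{\zeta'(2)}{\zeta(2)}+\frac{1-\gamma-\log\pi}2\Bigr)=(m-1)(c_0+C). \]
Here we have used $\zeta'(2)/\zeta(2)=c_0+\log2\pi+\gamma-\frac12$. So $e(L)=0$.

\medskip
STEP 2: \textbf{$t(L)=0$ in general.}
For $m\ge3$ the space $\bar L$ is isotropic. Its radical is zero, so $L_p$ contains $H$ by Hensel's lemma. Hence $e(L)=0$ follows by induction on $m$, from STEP 1 and Proposition \ref{key}.

\medskip
STEP 3: \textbf{$t(L)>0$.}
We induct on $t(L)$, for all ranks at once, and then on $D(L_p)$. Lemma \ref{addvector} gives a primitive embedding $L_{(p)}\subset L^+_{(p)}$ of corank one. The larger lattice is non-exceptional, its completion contains $H$, and $t(L^+)=t(L)-1$. Let $x$ be a primitive vector of $(L^+_{(p)})^*$ orthogonal to $L$. Choose the $\Z$-lattice $L^+$ so small away from $p$ that $x\in(L^+)^*$ and that the class $\kappa$ of $x$ is not $p$-primary.

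By induction, Proposition \ref{key} applies to $L^+$. It shows that the mean of $e(\alpha^\perp)$ over $Z(Q(x),\kappa)$ is zero. All these $\alpha^\perp$ are lattices in a space isometric to $V$. The vector $x$ gives a primitive embedding of $\Lambda_\kappa$ with complement $L_p$. So, by \ref{prim} and Proposition \ref{orbit}, the completions $\alpha^\perp_p$ are isometric to overlattices of $L_p$, and $L_p$ itself occurs with positive mass. A proper overlattice has smaller discriminant, and by Lemma \ref{mono} its invariant $t$ is not larger. Its error term therefore vanishes by induction. Hence $e(L)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hecke}]
The only proper overlattices of $L'=L\cap L^\dagger$ of $p$-power index are $L$ and $L^\dagger$, and $h(L)=h(L^\dagger)$. By assertion 3., the mixed volume equals
\[ h(L')+\frac{(p^a-1)+(p^b-1)}{p^{m-1}-1}\bigl(h(L)-h(L')\bigr)=h(L)+\frac{(p^a-1)(p^b-1)}{p^{m-1}-1}\bigl(h(L')-h(L)\bigr). \]
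We have $u(L'_p)=m-2$ and $\varepsilon(L'_p)=\varepsilon(L_p)=\varepsilon$. Therefore
\[ r(s):=\zeta_p(L';s)/\zeta_p(L;s)=1+\varepsilon(p-1)p^{-m/2-s}-p^{1-m-2s}, \]
and $\delta_p(L')=2p^{1-m}/r(0)$. Assertion 1.\ gives $h(L')-h(L)=(1-p^{1-m})\log p/r(0)$. Finally, $p^{m-1}r(0)$ is the number of non-zero isotropic vectors in $L/pL$.
\end{proof}

\begin{rem}
Let $\mathcal O$ be the ring of integers of an imaginary quadratic field in which $p$ is inert, with the negative of the norm form. Then $\delta_p(p\mathcal O)=\frac12+\frac1{p(p+1)}$, and we get $h(p\mathcal O)-h(\mathcal O)=(1-1/p)\log p$. In $H\perp H$ the lattice $p\mathcal O$ corresponds to elliptic curves of conductors $1$ and $p^2$. The value agrees with the formula of Nakkajima and Taguchi \cite{NT}, which was not used in the proof.
\end{rem}

\appendix
\section{Lemmas on quadratic lattices}

\begin{lem}\label{mono}
If $L'\supseteq L$ are $\Z_p$-lattices of the same rank, then $u(L')\ge u(L)$.
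\end{lem}
\begin{proof}
The kernel of $\bar L\to\bar L'/\rad\bar L'$ lies in $\rad\bar L$.
\end{proof}

In the next three lemmas $L$ is a $\Z_{(p)}$-lattice of rank $m$. An \emph{extension} of $L$ is a $\Z_{(p)}$-lattice containing $L$ primitively, with positive definite complement.

\begin{lem}\label{hull}
There is an extension $U$ of $L$ with $U_p\cong H^m$.
\end{lem}
\begin{proof}
On $L\oplus\Hom(L,\Z_{(p)})$ take the form $Q(x)+y(x)+pQ'(y)$, with $Q'$ sufficiently positive. Its reduction is non-degenerate and has an isotropic subspace of dimension $m$.
\end{proof}

\begin{lem}\label{addvector}
Let $L$ have signature $(m-2,2)$ and $t(L)>0$. There is a non-exceptional extension $L^+$ of rank $m+1$ such that $L^+_p$ contains $H$ and $\rad\bar L^+$ is a hyperplane in $\rad\bar L$.
\end{lem}
\begin{proof}
Choose $v\in L$ with $0\ne\bar v\in\rad\bar L$. Put $L^+=L\oplus\Z_{(p)}e$, where $\ip{e,\cdot}$ is any linear form on $L$ with $\ip{e,v}=1$. Then $\bar v,\bar e$ span a hyperbolic plane, and $\rad\bar L^+=\rad\bar L\cap\bar e^\perp$. We have $L^+\otimes\Q=V\perp\ip a$. By varying $Q(e)\in\Z_{(p)}$ we can make $a$ positive and prescribe its square class at a prime $\ell\ne p$. If $m=3$, we make the discriminant a non-square at $\ell$. If $m=2$, we choose $\ell$ with $V_\ell$ anisotropic, and $a$ such that $V_\ell$ does not represent $-a$.
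\end{proof}

\begin{lem}\label{minimal}
Let $L$ have signature $(m-2,2)$, and put $t=t(L)$. There is a maximal extension $L^\sharp$ of rank $m+t$ for which one of the following holds.
\begin{enumerate}
\item $L^\sharp$ is self-dual, and $t(L_p\cap x^\perp)\le t$ for all $x\in L_p^\sharp$ with $Q(x)$ a unit.
\item $p=2$, $L_2^\sharp$ is the orthogonal sum of a self-dual lattice and $\Z_2y$ with $Q(y)$ a unit, and $t(L_2\cap x^\perp)\le t$ for all $x\in(L_2^\sharp)^*\setminus L_2^\sharp$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma \ref{addvector} $t$ times. The result has $t(L^\sharp)=0$. So it is maximal, and has one of the two shapes described. The space $R=\rad\bar L$ pairs perfectly with the $t$ new vectors. Hence $\bar L=R^\perp$ in $\bar L^\sharp$.

In case 1 we have $\bar x\notin R=\bar L^\perp$. So the reduction of $L_p\cap x^\perp$ is $(R+\F_p\bar x)^\perp$. Its radical is an isotropic subspace of $R+\F_p\bar x$, and so has dimension at most $t$.

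In case 2 we have $\bar y\in R^\perp=\bar L$, and $\ip{x,y}$ is odd. So $\bar L$ is the orthogonal sum of $\F_2\bar y$ and the reduction of $L_2\cap x^\perp$. The radical of the latter lies in $R$.
\end{proof}

\section{Positivity of the correction}

\begin{prop}\label{positive}
If the $\Z_p$-lattice $L$ is not maximal, then $\delta_p(L)>0$.
\end{prop}
\begin{proof}
Let $B_k$ be the sum of $\xi_p(L')$ over the overlattices with $L'/L$ of rank $k$. Then $B_1>0$, and
\[ \xi_p(L)\delta_p(L)=\sum_{k\text{ odd}}\bigl(B_k-(p^k-1)B_{k+1}\bigr)\prod_{i=1}^{k-1}(p^i-1). \]
If $B_k=0$, then $B_{k+1}=0$. So it suffices to show that $(p^k-1)B_{k+1}<B_k$ for odd $k$ with $B_k\ne0$.

The value $\zeta_p(\,\cdot\,;0)$ is $2$ if $u=0$. If $u>0$, it lies between $p/(p+1)$ and $p/(p-1)$. Let $\rho(L')$ be the maximum of $\zeta_p(L'')/\zeta_p(L')$ over $L''\supseteq L'$. By Lemma \ref{mono}, $\rho(L')\le(p+1)/(p-1)$.

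We count pairs $L'\subset L''$ of overlattices such that $L''/L$ has rank $k+1$ and smallest elementary divisor $p^b$, and $L'/L$ is a direct summand with quotient $\Z/p^b$. Each $L''$ occurs in at least $p^{bk}$ pairs, since a fixed cyclic summand has that many complements.

Conversely, fix $L'$ and $b$. Then $L''=L'+\Z_p\,x/p^b$ for some $x\in L/p^bL$ with $0\ne\bar x\in\rad\bar L$. There are fewer than $p^{bm-u}$ such $x$, where $u=u(L)$. Each $L''$ arises from $p^{b(k+1)}(1-1/p)$ of them. So there are fewer than $p^{b(m-k-1)-u}/(1-1/p)$ lattices $L''$. Each satisfies $\xi_p(L'')\le p^{-b(m-1)}\rho(L')\xi_p(L')$. Summing over $b\ge1$ gives
\begin{equation}\label{count}
(p^k-1)B_{k+1}<\frac{p^{1-u}}{(p-1)(p^k+1)}\sum_{L'/L\text{ of rank }k}\rho(L')\,\xi_p(L').
\end{equation}
The right side is at most $B_k$, except possibly if $p=2$, $k=1$ and $u=0$.

In that case the image of $L$ in $\bar L'$ is an isotropic hyperplane. So $\bar L'/\rad\bar L'$ is zero, a line, or a hyperbolic plane. Hence $\rho(L')=1$, unless $u(L')=1$, when $\rho(L')\le2$. If $[L':L]=2$, then only $b=1$ occurs, and each $L''$ occurs in three pairs instead of two. Such an $L'$ therefore contributes less than $\frac23\xi_2(L')$ to the count in all cases. Let $B^*$ be the part of $B_1$ with $u(L')=1$ and $[L':L]\ge4$. The count leading to (\ref{count}) now gives
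\[ B_2<\tfrac23(B_1-B^*)+\tfrac43B^*. \]

For $L'$ occurring in $B^*$, the lattice $L+2L'$ has $u=0$, and its quotient by $L$ is cyclic and non-zero. Moreover $\xi_2(L')=2^{-m}\xi_2(L+2L')$. At most $2^{m-1}$ lattices $L'$ give the same $L+2L'$. Thus $B^*\le\frac12(B_1-B^*)$, and $B_2<\frac89B_1$.
\end{proof}

\end{document}
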